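\documentclass[11pt,a4paper]{llncs}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\occ}{\mathit{occ}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Near-Optimal Pattern Searches in Space Linear in LZ77}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that a text of length $n$ whose LZ77 parsing has $z$ phrases can be
indexed in $O(z)$ words, so that the $\occ$ occurrences of a pattern of length
$m$ are located in worst-case time $O(m+(\occ+1)\log^\eps n)$, for any constant
$\eps>0$. This time was known only for indexes that can be almost
logarithmically larger, while the search time in $O(z)$ words depended on the
height of the parsing. The result holds for every bidirectional macro scheme.
It rests on two structures. The first reads the text from any stored position in
constant time per symbol. The second matches all the suffixes of a pattern
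against a set of strings that can only be read sequentially, using $O(1)$ words
per string.
\end{abstract}

\section{Introduction and Related Work}

A self-index replaces a text $T[1..n]$ by a structure that locates patterns and
extracts substrings. On highly repetitive texts, the natural target for its size
is the number $z$ of phrases of the LZ77 parsing \cite{ZL77}. Kreft and Navarro
\cite{KN11}, building on K\"arkk\"ainen and Ukkonen \cite{KU96}, gave a
self-index of $O(z)$ words. It finds the $\occ$ occurrences of $P[1..m]$ in time
$O(m^2h+m\log z+\occ(\log z+\Delta\log\Delta))$, where $h$ is the height of the
parsing and $\Delta$ is the nesting depth of its sources. Both can be
polynomial in $n$. Choosing another parsing does not remove the problem: Shibata
and Fujie \cite{SF26} proved that polylogarithmic height may require
$\Omega(z\log n/\log\log n)$ phrases.

Later indexes obtained good worst-case times by using more space, first
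$O(z\log(n/z))$ words \cite{GGKNP14,BEGV18} and then $O(\gamma\log(n/\gamma))$
words, where $\gamma$ is the size of the smallest string attractor
\cite{CEKNP21}. The best result in this line is due to Kociumaka, Navarro and
Olivares \cite{KNO}. They search in time $O(m+(\occ+1)\log^\eps n)$ within
$O(\delta\log\frac{n\log\sigma}{\delta\log n})$ words, where $\delta$ is the
substring complexity and $\sigma$ the alphabet size. Kosolobov \cite{Kos26}
obtains the same time with a construction in compressed space. The space bound
of \cite{KNO} is optimal as a function of $n$, $\sigma$ and $\delta$, but $z$ is
always within it \cite{KNP23} and can be much smaller. Indeed, that index stores
a run-length grammar, which may need $\Omega(z\log n/\log\log n)$ words
\cite{BGGP18}.

Other fast structures are linear in measures that may also exceed $z$. The
$r$-index \cite{GNP20} is linear in the number $r$ of runs of the
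Burrows-Wheeler transform, which can be $\Omega(z\log n)$. Fast access is
possible in space linear in the LZ-End parsing \cite{KS22,BG26}, but that
parsing, like the smallest grammar, can have size $\Omega(z\log n)$
\cite{BGJ26}. As far as we know, no index of $O(z)$ words was known to search
even in time polynomial in $m$, $\occ$ and $\log n$.

In this paper we obtain search time $O(m+(\occ+1)\log^\eps n)$ within $O(z)$
words (Theorem~\ref{thm:main}). More generally, the space is $O(b)$ words for
any bidirectional macro scheme with $b$ phrases. The smallest such scheme is,
up to a constant factor, no larger than $z$, $r$, or any run-length grammar
\cite{NOP21}. The index extracts $\ell$ symbols in time $O(\ell)$ next to a
phrase boundary, and in time $O(\ell+(n/b)^\eps\log n)$ anywhere.

There are two new ingredients. First, if the text positions are numbered in
preorder of the forest of copies, then the map from each position to the next
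one has only $O(b)$ runs (Theorem~\ref{thm:cursor}). This is a converse to the
known derivation of a macro scheme from the runs of the Burrows-Wheeler
transform \cite{GNP20,NOP21}. It gives sequential access, but no fast access to
fingerprints, which earlier indexes use to verify their candidate matches.
Second, Lemma~\ref{lem:suffixes} verifies all the candidates together without
such access.

We also rely on several known ideas. The split into primary and secondary
occurrences is from \cite{KU96}. Trying only locally consistent splits of the
pattern, and checking a single occurrence at the end, follow \cite{CEKNP21}.
Our sampling is a variant of synchronizing sets \cite{KK19}, built from
minimizers \cite{SWA03}, ruling sets \cite{AGLP89} and Linial's coloring
\cite{Lin92}. The maps between levels in Lemma~\ref{lem:suffixes} are in the
spirit of the compressed suffix array \cite{GV05}. For single symbols of an LZ77
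parsing, an access trade-off like Theorem~\ref{thm:extract} already follows from
the height-bounded parsings of \cite{SF26}. Our version covers macro schemes
and is additive in $\ell$.

\section{Access to the Parsed Text}

We use the word RAM with $\Theta(\log n)$-bit words and an integer alphabet of
size $n^{O(1)}$. The first and last symbols of $T$ are sentinels, which occur
nowhere else, are absent from the patterns, and are never extracted.

\begin{definition}[\cite{SS82}]
A \emph{macro scheme} cuts $T$ into $b$ phrases. A phrase is either one
\emph{explicit} symbol or is \emph{copied} from another occurrence in $T$, its
\emph{source}. For a position $i$ in a copied phrase, $f(i)$ is the
corresponding position of the source. Iterating $f$ must always lead to an
explicit symbol. We call $E$ the set of the last positions of the phrases.
\end{definition}

An LZ77 or LZ-End parsing with $z$ phrases gives a scheme with $b=O(z)$. We use
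the following tools, all of linear space and with worst-case query times.
\begin{itemize}
\item Perfect hashing \cite{FKS84}, and predecessor search in time
$O(\log\log n)$ \cite{Wil83}. Together with range maximum queries, the latter
reports the $k$ points of a set that lie in a quadrant in time
$O(\log\log n+k)$.
\item Range successor queries \cite{NN12}. On an $N\times N$ grid with one point
per row and column, they list the points of a rectangle one by one. Each point,
and the end of the list, takes time $O(\log^\eta N)$, for any constant $\eta>0$.
\item Move structures \cite{NT21}. Let a permutation of $[1..n]$ be a
translation on each of $k$ intervals. These can be refined into $O(k)$ intervals
so that, given an element and its interval, we obtain its image and the interval
of the image in constant time.
\item Fingerprints \cite{KR87}. For any family of $n^{O(1)}$ strings of length
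$n^{O(1)}$ there is an $O(\log n)$-bit function $\phi$ that separates their
distinct substrings of equal length. After $O(m)$ time on $P$, it is evaluated
on any substring of $P$ in constant time.
\item Weak prefix search \cite{BBPV10} (see \cite[Sec.~3]{BEGV18}). For $N$
sorted strings it uses $O(N)$ words. After $O(m)$ time on $P$, it maps any
substring $Q$ of $P$ to a range of strings in time $O(\log m)$. If some string
starts with $Q$, this is the range of all such strings.
\end{itemize}

A string is \emph{$d$-periodic} if it has a period at most $d$. The theorem of
Fine and Wilf \cite{FW65} gives the following fact.
\begin{quote}
(P) A $d$-periodic string has the same smallest period as each of its substrings
of length at least $2d$.
\end{quote}
Hence two $d$-periodic fragments that overlap in $2d$ positions have a
$d$-periodic union. A \emph{run} is a maximal fragment with a given smallest
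period $p$ and length at least $2p$. The \emph{root} of such a periodic string
is the least rotation of its first $p$ symbols; its occurrences are spaced
exactly $p$ apart.

At scale $d$, the \emph{window} of position $t$ of a string $W$ is
$W[t..t+3d-1]$, and we consider only positions with a complete window. We call
$t$ \emph{periodic} if its window is $d$-periodic, and \emph{aperiodic}
otherwise. Aperiodic positions at distance at most $d$ have different windows.
By (P), the periodic positions followed by an aperiodic one are more than $d$
apart, and so are the aperiodic positions followed by a periodic one.

\subsection{Sequential Access}

\begin{theorem}\label{thm:cursor}
A text with a macro scheme of $b$ phrases can be stored in $O(b)$ words so that
each position $i$ has a forward \emph{cursor} of $O(1)$ words, from which $T[i]$
and the cursor of $i+1$ are computed in constant time. The same holds backwards.
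\end{theorem}

\begin{proof}
Consider the forest on $[1..n]$ in which $f(i)$ is the parent of $i$. Let $C(v)$
be the list, in text order, of the phrases whose sources contain $v$. Node $v$
has one child in each phrase of $C(v)$, and we order its children accordingly.
Over all $v$, passing from $C(v)$ to $C(v+1)$ takes at most $2b$ insertions and
deletions. Order the trees arbitrarily, let $\pi(i)$ be the preorder number of
$i$, and define $\Psi(\pi(i))=\pi(i+1)$ for $i<n$ and $\Psi(\pi(n))=\pi(1)$.

Write the forest as balanced parentheses. For a parenthesis $x$ of node $i$, let
$\mathit{next}(x)$ be the following parenthesis, and let $\mathit{shift}(x)$ be
the parenthesis of the same kind of node $i+1$. Call $x$ \emph{regular} if
$\mathit{next}(\mathit{shift}(x))$ and $\mathit{shift}(\mathit{next}(x))$ are
defined and equal.

The opening parenthesis of $i<n$ is regular if $C(i)=C(i+1)$, because then $i$
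and $i+1$ are both leaves or have consecutive positions as first children. So at
most $2b+1$ opening parentheses are irregular.

Now take the closing parenthesis of $i\notin E$. Positions $i$ and $i+1$ lie in
one copied phrase $F$, and their parents are some $v$ and $v+1$. If $F$ has the
same successor in $C(v)$ and $C(v+1)$, the next siblings of $i$ and $i+1$ are
consecutive positions. If it is last in both lists, the next parentheses close
$v$ and $v+1$. In both cases the parenthesis is regular. Otherwise, the
successor of $F$ in one of the two lists is inserted or deleted at this step,
and we charge that change. No change is charged twice. Including those of $E$,
at most $3b$ closing parentheses are irregular.

Let $\pi(i')=\pi(i)+1$, and consider the stretch from the opening parenthesis of
$i$ to just before that of $i'$. All its parentheses but the first are closing.
If they are all regular, shifting them shows that $\pi(i'+1)=\pi(i+1)+1$. The
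stretches are disjoint, so $\Psi(x+1)=\Psi(x)+1$ holds for all but $5b+1$ values
of $x$. Moreover, each of the at most $b$ trees is an interval of preorder
numbers, and all its nodes carry the same symbol. Thus $[1..n]$ splits into
$O(b)$ intervals on which $\Psi$ is a translation and the symbol is constant. We
build move structures for $\Psi$ and $\Psi^{-1}$. A cursor is $\pi(i)$ together
with its interval. \qed
\end{proof}

\subsection{Cutting the Text into Blocks}

We will use twice the following \emph{thinning} procedure \cite{AGLP89}. The
positions have $c$-bit colors, some of them are alive, and a distance $d\ge0$ is
given. Round $j=1,\dots,c$ kills every alive position whose $j$th bit is 1 and
that has, within distance $d$, an alive position whose $j$th bit is 0. Three
properties follow by induction on the rounds. Survivors within distance $d$ have
the same color. Every initially alive position has a survivor within distance
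$cd$. Survival depends only on the colors and initial states within distance
$cd$.

\begin{lemma}\label{lem:marks}
Let $s\ge1$ and $\rho=7s\le n$. We can \emph{mark} some strings of length
$\rho$, including the prefix and the suffix of $T$, so that the following holds,
where a position is marked if a marked string starts there.
\begin{enumerate}
\item[(a)] Any $s$ consecutive positions of $T$ include $O(\log s+\log\log n)$
marked ones.
\item[(b)] A substring of $T$ of length at least $2\rho$ that contains no marked
string is $s$-periodic.
\item[(c)] The intervals $(e-\rho,e]$, for $e\in E$, contain $O(b)$ marked
positions in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Work at scale $s$ and rank the distinct windows of $T$ at random. An aperiodic
position $t$ is a \emph{candidate} if it is adjacent to a periodic one, or if
one of the intervals $[t,t+s)$ and $(t-s,t]$ is entirely aperiodic and $t$ has
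the least rank in it. The second event has probability at most $2/s$, and the
first occurs $O(1)$ times per $s$ positions. Hence some ranking has $O(b)$
candidates within distance $\rho$ of $E$, and we fix it. An interval of at least
$2s$ positions without candidates is entirely periodic: otherwise it contains
two adjacent positions of different kinds, or its position of least rank is a
candidate.

Take a prime $q=\Theta(s\log n)$ larger than $s\lceil\log n\rceil$. Read the bits
of each rank as the coefficients of a polynomial over $\mathbb F_q$. For a
position $t$, let $y$ be the least point where its polynomial differs from those
of all the different windows at $t+1,\dots,t+s$. It exists because distinct
polynomials agree on at most $\log n$ points. The color of $t$ is $y$ together
with the value at $y$. It has $c=O(\log s+\log\log n)$ bits, and aperiodic
positions within distance $s$ get different colors.

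Thin the candidates with $d=\lfloor s/c\rfloor$. The survivors are more than $d$
apart, every candidate has one within distance $s$, and the survival of $t$ is
determined by $T[t-2s..t+5s-1]$. We mark this string for each survivor $t$ for
which it lies within $T$. We also mark the prefix and the suffix of $T$, and
every substring of length $\rho$ that is not $s$-periodic but becomes so when
its first or last symbol is deleted. By (P), strings of the last kind start
$O(1)$ times per $s$ positions. This proves (a) and (c).

For (b), let $X$ be such a substring. It has no survivor in $[2s+1,|X|-5s+1]$,
and so no candidate in $[3s+1,|X|-6s+1]$. These positions are therefore
periodic, and $X[3s+1..|X|-3s]$ is $s$-periodic and of length at least $8s$. If
its period broke inside $X$, then $X$ would contain a marked string of the last
kind. \qed
\end{proof}

We also allow the \emph{trivial scale}, where $\rho=1$ and every symbol is
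marked. If $u<u'$ are consecutive marked positions, we call $T[u..u'+\rho-1]$ a
\emph{block}. Let $T'$ be the sequence of the blocks of $T$, with equal blocks
regarded as equal symbols. Let $Z$ contain, for each $e\in E$, the marked
positions in $(e-\rho,e]$ and the nearest marked position on each side of that
interval. By (c), $|Z|=O(b)$.

\begin{lemma}\label{lem:blocks}
A fragment of $T$ that contains a position of $E$ and a marked string contains a
marked string starting in $Z$. Every block equals a block starting in $Z$, and
$T'$ has a macro scheme of size $O(b)$.
\end{lemma}

\begin{proof}
Let the fragment contain $e\in E$ and the marked string at $u$. If
$u\notin(e-\rho,e]$, then the marked position nearest to that interval on the
side of $u$ also has its string inside the fragment. This proves the first
claim.

A block that contains a position of $E$ starts in $Z$. So a maximal sequence of
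consecutive blocks not starting in $Z$ lies inside one copied phrase. Marking
depends only on content, so its copy in the source is a sequence of the same
blocks. We make these sequences the copied phrases of $T'$, and the blocks
starting in $Z$ its explicit symbols. The starting positions of the blocks
follow $f$, so every chain of copies ends in $Z$. \qed
\end{proof}

Thus there are $O(b)$ distinct blocks and marked strings, and
Theorem~\ref{thm:cursor} gives cursors on $T'$ within $O(b)$ words.

\subsection{Extracting Arbitrary Substrings}

\begin{theorem}\label{thm:extract}
Let $\tau\ge2$ be an integer and $\lambda=\max(1,\lceil\log_\tau(n/b)\rceil)$.
With $O(b\lambda)$ words we can extract any $\ell$ consecutive symbols of $T$ in
time $O(\ell+\lambda\tau\log n)$.
\end{theorem}

\begin{proof}
We may assume $b\ge7$. Level 0 is $T$. Level $k$, for $1\le k<\lambda$, is the
sequence of blocks for $s=\tau^k$. Each distinct block stores its length and a
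\emph{representative} occurrence starting in $Z$, with a cursor on $T$. If its
length is at least $2\rho+2$, then by (b) it is $s$-periodic once its first and
last symbols are deleted, and we store that period. Shifting by multiples of the
period, any range of a block that avoids its last symbol equals a range that
starts $O(s)$ positions after the start of the representative.

The \emph{entry points} of level $\lambda-1$ are the positions
$1,1+\lceil n/b\rceil,\dots$ Those of a level $k<\lambda-1$ are the starts of
the representatives of level $k+1$. An entry point stores a cursor to the last
block of its level that starts at or before it, and the position of that block.

We descend from level $\lambda-1$. At level $k$ the range to extract starts
$O(\tau^{k+1})$ positions after a known entry point. If $k=0$ we walk to it and
read it. Otherwise, by (a), we reach the last block starting at or before the
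range in $O(\tau\log n)$ steps. If $\ell\le\tau^k$, the range lies in this block
and avoids its last symbol, so we move it to the representative and go down one
level. If $\ell>\tau^k$, we keep walking, cut the range at the starts of the
blocks, and read each part from the representative of its block. Only the first
part requires skipping symbols, and it skips $O(\tau^k)=O(\ell)$ of them. \qed
\end{proof}

\section{Searching for Patterns}

An occurrence of $P$ is \emph{secondary} if it lies inside a copied phrase, and
\emph{primary} otherwise. A primary occurrence contains a position of $E$. We
assume for now that $P$ occurs in $T$, so that fingerprints identify its
substrings exactly. The assumption is removed at the end of the section.

\subsection{Primary Occurrences}\label{sec:primary}

Fix the trivial scale, or a scale with $2\rho\le m$. A hash table of the marked
strings gives, in time $O(m)$, the set $J$ of the positions where a marked
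string starts in $P$. Let $m'=|J|$, and suppose first that $m'>0$.

\paragraph{The Grid.}
For $u\in Z$, let $u^-$ be its predecessor in $Z$, or 0 if there is none. The
\emph{right string} of $u$ is $T[u..n]$, and its \emph{left string} is
$T[u^-+1..u+\rho-1]$ reversed. Both get a new terminator at the end. We sort the
right and the left strings as described below, and store a point for each $u$ at
its two ranks.

For $j\in J$, consider the right strings that start with $P[j..m]$ and the left
strings that start with $P[1..j+\rho-1]$ reversed. Point $u$ is in the resulting
rectangle exactly when $P$ occurs at $q=u-j+1$ and $q>u^-$, that is, when $u$ is
the first element of $Z$ from $q$ on. So no occurrence is found twice, and by
Lemma~\ref{lem:blocks} every primary occurrence is found. We discard the
secondary ones with a predecessor search in $E$. Given the ranges, this takes
time $O((m'+\occ)\log^\eta n)$.

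\paragraph{Finding the Ranges.}
We describe the right side. The left side is symmetric, with reversed marked
strings, reversed blocks and backward cursors.

A string that starts with a marked string decomposes into blocks followed by a
\emph{tail}, which goes from its last marked string to its end. Collect the
distinct blocks of $T$ and the tails of the right strings. These $O(b)$ strings
form a prefix-free set, since a block has its second marked string at its end,
while a tail has only one and ends in the terminator. We \emph{name} them by
lexicographic rank and sort the right strings as sequences of names. Equal
sequences are stored once, with their multiplicity. Each keeps a cursor on $T'$,
its number of blocks and the name of its tail, so it can be read in constant
time per name.

Hashing turns the blocks of $P$ into a sequence $P'$ of $m'-1$ names. The tail
of $P$ is a prefix of a block of $T$. Hence one descent in a Patricia tree of
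the named strings finds, in time $O(m)$, the interval $I$ of the names that have
this tail as a prefix. It remains to find, for each of the $m'$ suffixes of $P'$
(including the empty one), the sequences that start with that suffix followed by
a name in $I$. We have two methods, each using $O(b)$ words.

The \emph{direct method} descends with each suffix in a Patricia tree of the
sequences, and checks the result by reading one sequence. If the suffix ends
inside an edge, we read one more name. Otherwise we search for the ends of $I$
among the children of the node. The total time is $O(m'(m'+\log\log n))$.

The \emph{batched method} writes the names in binary with a fixed length. Then
$I$ is a union of $O(\log n)$ intervals, each formed by the names with a given
nonempty prefix. For each such prefix we append it to the encoding of $P'$ and
apply Lemma~\ref{lem:suffixes} below. The family $\mathcal P$ of that lemma
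consists of the encodings of the substrings of $T'$, each followed by a prefix
of a name. The total time is $O(m'\log^{10}n)$.

\paragraph{Periodic Patterns.}
If $J$ is empty, then $P$ is $s$-periodic by (b). We compute its smallest period
$p$ and its root in time $O(m)$. Each primary occurrence lies in an $s$-periodic
run of $T$ that has length at least $2\rho$ and meets $E$. Such runs overlap in
fewer than $2s$ positions, so there are $O(b)$ of them.

For a periodic string, let $\alpha$ be the number of symbols before the first
occurrence of its root, and $\beta$ the number of remaining symbols. A run with
the root of $P$ contains $P$ exactly when $\alpha\ge\alpha_P$ and
$\beta\ge\beta_P$, or when $\beta\ge\beta_P+p$. We store the points
$(\alpha,\beta)$ separately for each root, so two quadrant queries give the runs
that contain $P$. In each of these runs we list the occurrences, which are
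spaced $p$ apart, and keep the primary ones. The time is
$O(m+(\occ+1)\log\log n)$.

\subsection{Matching All the Suffixes of a Pattern}

\begin{lemma}\label{lem:suffixes}
Let $S_1<\dots<S_N$ be strings, each ending in a terminator that is not used
otherwise, and assume that the first $\ell$ symbols of any $S_i$ can be read in
time $O(\ell)$. Let $\mathcal P$ be a family of patterns without terminators.
Let $N$, $|\mathcal P|$ and all the lengths be $n^{O(1)}$. There is a structure
of $O(N)$ words that, given $P[1..m]\in\mathcal P$, finds for every $j$ the
range of the strings that start with $P[j..m]$, in total time $O(m\log^8n)$.
\end{lemma}

Weak prefix search gives one candidate string for each $j$, but reading them all
could take quadratic time. We verify them in stages of growing length. At each
stage, the candidates that are aligned at the same position of $P$ belong to a
few lists, sorted by what follows that position, so binary searches settle them
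together. The difficulty is to store the ranks of a string in all its lists
within $O(\log n)$ bits on average. The rest of this subsection is the proof.

Let $\phi$ be a fingerprint for the $S_i$ and $\mathcal P$, with
$w=\Theta(\log n)$ bits. Put $K=4w+4$ and $d_k=K^k$. There are
$O(\log n/\log K)$ relevant \emph{levels} $k$, and $\log K=\Theta(\log\log n)$.

\paragraph{Cuts.}
Let $W$ be a substring of some $S_i$ or of a pattern, and let $d=d_k$ with
$k\ge1$. Thin the aperiodic positions of $W$ at scale $d$, with distance $d$,
using the fingerprints of their windows as colors. A position $x=t+(w+3)d$ of
$W$ is a \emph{$k$-cut} if $t$ is aperiodic and $t+1$ is periodic, or if $t>wd$
and $t$ survives. Cuts have three properties.
\begin{enumerate}
\item[(C1)] Whether $x$ is a $k$-cut depends only on $W[1..x]$, and a $k$-cut of
a substring of $W$ is a $k$-cut of $W$.
\item[(C2)] The $k$-cuts are the union of two sets with gaps larger than $d_k$.
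\item[(C3)] If position 1 is aperiodic and $|W|\ge d_{k+1}$, there is a $k$-cut
$x\le d_{k+1}$.
\end{enumerate}
The first holds because thinning is local, and the second because nearby
aperiodic positions have different colors. For the third, either an aperiodic
$t\le2wd$ is followed by a periodic position, or $2wd+1$ is aperiodic and there
is a survivor $t\in[wd+1,3wd+1]$. In both cases $x\le(4w+3)d+1\le Kd$.

\paragraph{Checkpoints.}
Let $X$ be some $S_i$ or a suffix of a pattern. Its \emph{checkpoint} of level 0
is the empty string, which we call \emph{plain}. For $k\ge1$ with
$|X|\ge3d_k$, let $p$ be the smallest period of $X[1..3d_k]$.
\begin{itemize}
\item If $p>d_k$, the prefix of $X$ that ends at its first $k$-cut, if there is
one, is a \emph{plain} checkpoint of level $k$.
\item If $k$ is the least positive level with $p\le d_k$, then $X[1..3d_k]$ is a
\emph{periodic} checkpoint of level $k$. Note that $d_{k-1}\le p\le d_k$.
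\item Otherwise $X$ has no checkpoint of level $k$.
\end{itemize}
A checkpoint of level $k\ge1$ has length between $3d_k$ and $d_{k+1}$. By (C1),
if a checkpoint $A$ of $X$ is a prefix of $X'$, then $X$ and $X'$ have the same
checkpoints up to $A$.

A checkpoint $A$ of $X$ of level $k$ has an \emph{offset} $\mu$, a \emph{reach}
$\nu$ and a \emph{next level} $k^+$. If $A$ is plain, then $\mu=\nu=|A|$ and
$k^+=k+1$. If $A$ is periodic, let $X[1..R]$ be the longest prefix with period
$p$. Then $\mu$ is the end of the last occurrence of the root in $X[1..R]$,
$\nu=R+1$, and $k^+$ is the least level with $3d_{k^+}>R$. The \emph{key} of $X$
at $A$ is $X[\mu+1..|X|]$. We need two facts.
\begin{enumerate}
\item[(F1)] The checkpoint $A^+$ following $A$, if it exists, has level $k^+$.
It exists if $|X|\ge d_{k^++1}$.
\item[(F2)] Let $\mu^+$ be the offset of $A^+$. Then $\nu\le3d_{k^+}\le\mu^+$ if
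$A^+$ is plain, and $\nu\le2d_{k^+}<\mu^+$ if it is periodic.
\end{enumerate}
To prove (F1), note that for $k<k'<k^+$ the prefix $X[1..3d_{k'}]$ has period
$p\le d_k$, so level $k'$ has no checkpoint. If $k\ge1$ and $|X|\ge3d_{k^+}$,
then $X[1..3d_{k^+}]$ is not $d_{k^+-1}$-periodic. For plain $A$ this is
inherited from $X[1..3d_k]$. For periodic $A$, (P) would otherwise extend period
$p$ beyond $R\ge3d_{k^+-1}$. So the third case of the definition does not arise
at level $k^+$, nor does it when $k=0$. By (C3), $A^+$ then exists at level
$k^+$ if $|X|\ge d_{k^++1}$, and a shorter $X$ has no checkpoint above that
level.

For (F2), the bounds on $\mu^+$ are immediate. Also, $\nu\le d_{k^+}$ if $A$ is
plain, and $\nu\le3d_{k^+}$ always. If both checkpoints are periodic and
$R\ge2d_{k^+}$, then (P) gives period $p$ to $A^+$, contradicting $R<3d_{k^+}$.

\paragraph{Lists.}
The distinct plain checkpoints of level $k$ of the $S_i$ form a forest, where
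the parent of a checkpoint is its longest proper suffix in the set. We decompose
this forest into heavy paths \cite{ST83}. The \emph{light depth} of a node is
the number of light edges above it, which is at most $\log N$. The nodes that
are suffixes of a given string form a path from a root, and on this path the
light depth identifies the heavy path.

For each heavy path we form a \emph{list} of the $S_i$ whose checkpoint lies on
it. For each level and root we form a list of the $S_i$ that have a periodic
checkpoint with that level and root. A list is sorted by key, with ties broken
by $i$. In particular, level 0 has the single list $S_1,\dots,S_N$. In any list,
the prefixes $S_i[1..\mu]$ of its members are all suffixes of the longest one.
The \emph{name} of a list consists of its level, its type, and the length and
fingerprint of either the top node of its path or its root.

The lists are not stored. We store a weak prefix search structure for the $S_i$,
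and a \emph{record} for each $S_i$. For every checkpoint, the record gives its
level, its type, and either its light depth or the number of occurrences of the
root in $S_i[1..R]$. This number is at most $3d_{k^+}/d_{k-1}$. So a checkpoint
takes $O((k^+-k)\log K)$ bits, and by (F1) a record takes $O(\log n)$ bits. A
checkpoint and the record together determine the offset.

\paragraph{From One List to the Next.}
Let two consecutive checkpoints of $S_i$ have lists $H,H^+$ and offsets
$\mu,\mu^+$. We call $(H^+,H,\mu^+-\mu)$ their \emph{class}. We now show how to
map the class and the rank of $S_i$ in $H$ to its rank in $H^+$, using
$O(N\log n)$ bits overall.

Fix $H^+$, and let $Y$ be the longest prefix $S_i[1..\mu^+]$ among its members.
Within a class, $S_i[\mu+1..\mu^+]$ is one fixed suffix of $Y$. Therefore the
members of a class have the same order in $H$ and in $H^+$. We encode their
ranks in $H^+$ by the Elias $\gamma$-codes of the gaps, starting from 0. A class
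with $a$ members takes $O(a+a\log(|H^+|/a))$ bits, by concavity.

To bound the sum, we describe the class of a member by a codeword. It consists
of the level $k$, type and light depth (if any) of the earlier checkpoint, in
$O(\log K)$ bits, and of the $\gamma$-code of an index defined as follows. Align
$S_i[1..\mu^+]$ with the end of $Y$.
\begin{itemize}
\item If $k=0$, the index is $\mu^+$.
\item If the checkpoint is plain and $k\ge1$, it ends at a $k$-cut of $Y$, by
(C1) and (F2). The index is the rank of this cut from the right. The cut gives
$\mu^+-\mu$ and, with the light depth, it gives $H$.
\item If it is periodic, then by (F2) and (P) the window of $Y$ at scale $d_k$
that ends at the position aligned with $R$ is periodic, and the next window is
not. The index is the rank of this transition from the right. The window gives
the root and its last occurrence, hence $H$ and $\mu^+-\mu$.
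\end{itemize}
Thus the codeword determines the class, and the code is prefix-free. The index
is $O(1+\mu^+/d_k)$, by (C2) and the spacing of transitions. If $k^{++}$ is the
next level of the later checkpoint, then $\mu^+\le3d_{k^{++}}$, so the codeword
has $O((k^{++}-k)\log K)$ bits. Give each class the shortest codeword of its
members. By the inequalities of Kraft and Gibbs, the sum of $a\log(|H^+|/a)$
over the classes of $H^+$ is at most the total length of the codewords of its
members. For each $S_i$, the values $k^{++}-k$ add up to $O(\log n/\log K)$.
Hence all the gaps take $O(N\log n)$ bits.

To find the right gap we use a simple monotone hashing (cf.\ \cite{BBPV09}).
Write each tuple (name of $H^+$, name of $H$, $\mu^+-\mu$, rank in $H$) as an
$O(\log n)$-bit integer. Sort these $O(N\log n/\log K)$ integers
lexicographically, so that the classes are contiguous, and cut them into groups
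of $\lceil\log n\rceil$. A group stores its first tuple and the answer for it, a
pointer to its data, and a prime modulo which its tuples are distinct. The
differences of its tuples have $O(\log^3n)$ prime factors in total, so a prime
of $O(\log\log n)$ bits suffices. Each tuple stores its residue, its gap, and a
bit telling whether it starts a class. The space is $O(N\log n)$ bits. A binary
search and a scan of one group answer for any existing tuple in time
$O(\log^2n)$.

\paragraph{The Search.}
Let $X_j=P[j..m]$. For each level we find the $d_k$-periodic runs of $P$ of
length at least $3d_k$, with their roots, in time $O(m)$. For this it suffices
to compute the period of each fragment of length $2d_k$ that starts at a
multiple of $d_k$, and to extend it unless it lies in a run already found.
Thinning takes time $O(mw)$ per level. This gives the checkpoints and offsets of
all the $X_j$.

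Call a checkpoint of $X_j$ \emph{real} if it is a prefix of some $S_i$. We
process the levels in increasing order. At the start of level $k$ we know the
real checkpoints of levels up to $k$ with their ranges of strings, and the names
of their lists for the levels below $k$. This is trivial for $k=0$. A level has
three steps.

\emph{1. Names.} A periodic checkpoint gives the name of its list directly. The
real plain checkpoints of level $k$ that end at position $x$ of $P$ are exactly
the nodes of the forest that are suffixes of $P[1..x]$. We read their light
depths from the records of strings in their ranges. Among those of equal light
depth, the shortest is the top of their heavy path, which gives the name.

\emph{2. Candidates.} Let $X_j$ have a real checkpoint $A$ of level $k$. Its
\emph{target} $Q$ is its next checkpoint, or $X_j$ itself if there is none. By
(F1), $|Q|\le d_{k^++1}$. We run a weak prefix search for $Q$ and let $S_i$ be
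the first string of the range returned. If $S_i$ starts with $Q$, that range is
correct. If not, no string starts with $Q$, and the answer for $j$ is empty. So
we only have to test $S_i$.

We reject $S_i$ if it is outside the range of $A$. Otherwise it shares with
$X_j$ all the checkpoints up to $A$. We know the names of their lists, and the
record gives the offsets of $S_i$. Starting from rank $i$ at level 0, we apply
the map between lists repeatedly and obtain the rank of $S_i$ in the list $H$
of $A$.

\emph{3. Verification.} If $Q$ is a periodic checkpoint, we reject $S_i$ unless
its record shows a periodic checkpoint of the same level, and we let $Q'$ be $Q$
cut after the last occurrence of its root. As $|Q'|>2d_{k^+}$, (P) shows that
$S_i$ starts with $Q$ if and only if it starts with $Q'$. For the other targets
let $Q'=Q$. By (F2), $Q'$ is all of $X_j$ or has length at least $\nu$.

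Let $\mu$ and $\mu_i$ be the offsets of $X_j$ and $S_i$ at $A$. They can differ
only if $A$ is periodic, and then they differ by a multiple of its period $p$.
In that case $S_i$ starts with $Q'$ exactly when all of $X_j$ has period $p$ and
$\mu_i>\mu$. Indeed, if the period breaks in $X_j$, it breaks within $Q'$, and a
match forces $\mu_i=\mu$. If it does not break, then $Q'=X_j$ and
$\mu\le|X_j|<\mu+p$.

If $\mu_i=\mu$, the two strings agree on their first $\mu$ symbols. It remains
to test whether the key of $S_i$ starts with $P[y..y']$, where $y=j+\mu$ and
$y'=j+|Q'|-1$. We gather these tests into \emph{batches} with equal
$(H,y,y',k^+)$, and sort each batch by rank in $H$. The successful tests of a
batch are then contiguous, and two binary searches find them. Each comparison
reads at most $d_{k^++1}$ symbols of one string. This completes level $k$.

\paragraph{Running Time.}
Apart from the binary searches, we spend $O(\log^4n)$ time per position and
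level. To count the batches, fix $k$ and $k^+$, and let $D=d_{k^+-1}$. If a
batch exists, then $D\le m$.

For plain checkpoints we have $D=d_k$, and either $k=0$ or $y-1$ is a $k$-cut of
$P$. So $y$ takes $O(m/D)$ values, each with $O(\log n)$ lists. For periodic
checkpoints, $(H,y)$ is determined by the run of $P$ that contains $A$. This run
is $D$-periodic and has length at least $3D$, and by (P) there are $O(m/D)$ such
runs.

Given $y$, the value $y'$ lies in an interval of length $O(K^2D)$. It is $m$, or
a $k^+$-cut of $P$, or the end of an occurrence of the root in a run of length
at least $3KD$ with period between $D$ and $KD$. By (C2) and (P), this leaves
$O(K^2)$ values.

There are thus $O((m/D)K^2\log n)$ batches, each costing $O(K^2D\log n)$, for a
total of $O(m\log^6n)$. Summing over the $O(\log^2n)$ pairs $(k,k^+)$ proves
Lemma~\ref{lem:suffixes}. \qed

\subsection{Secondary Occurrences}

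We store each source $T[x..y]$ as the point $(x,y)$. For every occurrence
$T[q..q+m-1]$ obtained, starting with the primary ones, a quadrant query gives
the sources with $x\le q$ and $y\ge q+m-1$. Each yields a secondary occurrence
in the corresponding phrase, which we process in turn. A secondary occurrence at
$q$ is produced only by the occurrence at $f(q)$, and iterating $f$ leads to a
primary one. So every occurrence is reported exactly once, at a cost of
$O(\log\log n)$ time.

\paragraph{Overall Bounds.}
We can now choose the scales and remove the assumption that $P$ occurs.

\begin{theorem}\label{thm:main}
Let $T[1..n]$ have a macro scheme of $b$ phrases, and let $0<\eps\le1$ be a
constant. There is a self-index of $O(b)$ words that locates the $\occ$
occurrences of any pattern of length $m$ in worst-case time
$O(m+(\occ+1)\log^\eps n)$. It extracts any $\ell$ consecutive symbols in time
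$O(\ell+(n/b)^\eps\log n)$, and in time $O(\ell)$ if they touch a phrase
boundary. In particular, the space is $O(z)$ words when the scheme is the LZ77
parsing.
\end{theorem}

\begin{proof}
We may assume that $n$ exceeds a constant depending on $\eps$, and that
$m\le n$. Let $\eta=\eps/4$, $m_0=\lceil\log^{2\eta}n\rceil$ and
$m_{i+1}=\lceil m_i^{3/2}\rceil$, stopping at the first $m_\kappa\ge\log^{11}n$.
Then $\kappa$ is a constant. We build the structures of
Section~\ref{sec:primary} for the trivial scale and for each
$s=\lfloor m_i/14\rfloor$, in $O(b)$ words overall. A pattern uses the largest
$m_i\le m$, so that $2\rho\le m$, or the trivial scale if $m<m_0$. In the first
case, Lemma~\ref{lem:marks}(a) gives $m'=O((m/m_i)\log\log n)$.

Apart from $O(m)$ time and $O(\log^\eta n)$ time per occurrence, the costs are
as follows.
\begin{itemize}
\item If $m<m_0$, the direct method and the grid take
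$O(m^2+m\log^\eta n)=O(\log^\eps n)$.
\item If $m_i\le m<m_{i+1}$ with $i<\kappa$, then $m'=O(m^{1/3}\log\log n)$. The
direct method and the grid take $O(m'^2+m'\log^\eta n)$, which is $O(m)$ because
$m\ge m_i\ge\log^{2\eta}n$.
\item If $m\ge m_\kappa$, the batched method and the grid take
$O(m'\log^{10}n)=O(m)$.
\end{itemize}
Periodic patterns and secondary occurrences fit within the claimed bound.

If $P$ occurs in $T$, the grid or the runs produce a first occurrence within
time $O(m+\log^\eps n)$. For an arbitrary $P$ we run the same algorithm, and
answer that $P$ is absent if an operation fails or no position is produced
within that time. The first position produced is within distance $m$ of a grid
point or of the start of a stored run. We keep cursors on $T$ at all these
places, so we can compare $P$ with the text there in time $O(m)$. If the
comparison succeeds, then $P$ occurs and the whole computation is valid. If it
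fails, $P$ is absent, since otherwise the position would have been correct.

For extraction we store cursors at the phrase boundaries, and use
Theorem~\ref{thm:extract} with $\tau=\max(2,\lceil(n/b)^\eps\rceil)$, for which
$\lambda=O(1)$. \qed
\end{proof}

Given the scheme, the index is built in expected polynomial time. Randomness is
used only to choose rankings, fingerprints and hash functions, and each choice
can be checked. The queries are deterministic and always correct.

\section{Conclusions}

The best search time known within $\delta$-optimal space can be achieved in
space linear in the LZ77 parsing, and even in any macro scheme, whatever the
height of the parsing and the nesting of its sources.

Two stronger statements are not proved here. One is polylogarithmic access to
arbitrary positions in $O(z)$ words. Theorem~\ref{thm:extract} reaches such
times with $O(z\log n/\log\log n)$ words, and our searches avoid the need for
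them. The other is search time $O(m+\occ)$ in $O(z)$ words. As $z=O(n/\log n)$
on binary texts, this would give an index of $O(n)$ bits with constant time per
occurrence for all of them. Finally, we have not optimized the construction or
implemented the index. Theorem~\ref{thm:cursor} needs only a move structure, and
seems the part most likely to be useful in practice.

\end{document}
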